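\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

\title{A solution to the initial value problem for the Ricci flow\\ with bounded measurable metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ricci--DeTurck flow on a closed manifold of dimension $n\ge 3$, for an initial metric which is measurable and lies between two positive multiples of a smooth metric. The general existence results known so far require the metric to oscillate little at small scales. We show that no such assumption is needed. There is always a smooth solution which obeys the scale invariant estimates of the small data theory and converges to the datum in every $L^p$, $p<\infty$. Its distance functions converge uniformly to the intrinsic distance of the datum. Every such metric is therefore the measured Gromov--Hausdorff initial value of a Ricci flow. The solution is not unique.
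\end{abstract}

\section{Introduction}

\subsection{The initial value problem in the class of bounded metrics}

Let $(M,h)$ be a smooth closed connected Riemannian manifold of dimension $n$. The covariant derivative $\nabla$, norms of tensors, balls $B(x,r)$ and integrals on $M$ all refer to $h$. The Ricci--DeTurck flow is the equation
\begin{equation}\label{rdt}
\partial_t g=\mathcal P(g)\equiv-2\,{\rm Ric}(g)+{\rm Lie}_X\,g,\qquad X^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij}\big).
\end{equation}
It is strictly parabolic, and its solutions are Ricci flows up to diffeomorphisms \cite{DeT}. By \cite{Shi},
\begin{equation}\label{shi}
\mathcal P(g)=g^{ab}\nabla_a\nabla_b g+Q(g)(\nabla g,\nabla g)+Z(x,g),
\end{equation}
where $Z$ is smooth and
\begin{equation}\label{Q}
\begin{aligned}
Q_{ij}=\tfrac12 g^{ab}g^{pq}\big(&\nabla_i g_{pa}\nabla_j g_{qb}+2\nabla_a g_{jp}\nabla_q g_{ib}-2\nabla_a g_{jp}\nabla_b g_{iq}\\
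&-2\nabla_j g_{pa}\nabla_b g_{iq}-2\nabla_i g_{pa}\nabla_b g_{jq}\big).
\end{aligned}
\end{equation}
The space $L^\infty$ is critical for this system. We consider measurable symmetric $2$-tensors $g_0$ such that, for some $\Lambda\ge1$,
\begin{equation}\label{data}
\Lambda^{-1}h\le g_0\le\Lambda h\quad\text{almost everywhere.}
\end{equation}
Such a metric has a volume measure ${\rm vol}_{g_0}$ and an intrinsic distance (see \cite{No})
\begin{equation}\label{dist}
d_{g_0}(x,y)=\sup\{u(x)-u(y):\ u\text{ Lipschitz},\ du\otimes du\le g_0\text{ a.e.}\},
\end{equation}
which is the Riemannian distance if $g_0$ is smooth. As in \cite{KL}, gradients of solutions will be measured in the Carleson norm
\[
[F]_\tau=\sup_{x\in M,\ 0<r^2\le\tau}\Big(r^{-n}\int_0^{r^2}\!\!\int_{B(x,r)}|F|^2\Big)^{1/2}.
\]
The question we address is the following.

\smallskip
$(\mathcal Q)$ \emph{Can the flow be started from every metric satisfying \eqref{data}?}

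\subsection{Statement of the results}

The answer is positive in dimension at least three.

\begin{theorem}\label{main}
Let $n\ge3$ and $\Lambda\ge1$. There are positive constants $T$, $L$ and $C_k$, $k\ge0$, depending only on $(M,h)$ and $\Lambda$, with the following property. For every measurable $g_0$ satisfying \eqref{data}, equation \eqref{rdt} has a smooth solution $g$ on $M\times(0,T]$ such that
\begin{itemize}
\item[i)] $L^{-1}h\le g\le Lh$, $\ [\nabla g]_T\le C_0$, and $|\nabla^kg(t)|\le C_k\,t^{-k/2}$ for $k\ge1$;
\item[ii)] $g(t)\to g_0$ in $L^p(M)$ as $t\to0$, for every $p<\infty$;
\item[iii)] $d_{g(t)}\to d_{g_0}$ uniformly on $M\times M$ as $t\to0$;
\item[iv)] $t\,\|{\rm Rm}(g(t))\|_\infty\to0$ as $t\to0$.
\end{itemize}
\end{theorem}

By i) and ii), $g$ is also a weak solution of \eqref{rdt} up to $t=0$. For the Ricci flow itself we deduce:

\begin{theorem}\label{ricci}
Let $n\ge3$ and let $g_0$ satisfy \eqref{data}. There is a smooth Ricci flow $\hat g$ on $M\times(0,T]$, with curvature $o(1/t)$ as $t\to0$, such that $(M,d_{\hat g(t)},{\rm vol}_{\hat g(t)})$ converges to $(M,d_{g_0},{\rm vol}_{g_0})$ in the measured Gromov--Hausdorff sense.
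\end{theorem}

This applies for instance to every piecewise flat metric on a smooth triangulation of $M$, whatever its cone angles.

The study of $(\mathcal Q)$ began with Simon \cite{Si}, who treated continuous metrics by choosing $h$ so that $\Lambda$ is close to $1$. Koch and Lamm \cite{KL,KL2} solved the problem for small measurable perturbations, and Litzinger and Simon \cite{LiS} for measurable metrics close to a smooth one. Large values of $\Lambda$ have been allowed under integrability conditions on the derivatives: $W^{2,2}$ in dimension four (Lamm and Simon \cite{LaS}), $W^{1,n}$ (Chu and Lee \cite{CL}), and conditions of Morrey type (Lee and Liu \cite{LL}). Each of these hypotheses makes the mean oscillation of $g_0$ small on small balls. Results which allow large oscillations, such as \cite{GS,ST}, rely on curvature conditions. To our knowledge, no existence result was available under \eqref{data} alone.

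\subsection{Non-uniqueness and two open questions}\label{open}

Theorem \ref{main} does not single out a solution. The proof shows that \emph{every} $g_0$, even a smooth one, is the datum of infinitely many solutions satisfying i)--iv). In particular our solutions need not be the classical one when it exists, and we do not claim that they preserve lower curvature bounds. We leave two questions open.

\smallskip
$(\mathcal O1)$ Does Theorem \ref{main} hold for $n=2$?

$(\mathcal O2)$ Under which weak lower bounds on the scalar curvature of $g_0$ can one find a solution that preserves the bound?

\subsection{On the proof of Theorem \ref{main}}

A fast oscillation in the initial metric dies out quickly, but it leaves behind a change of the metric which is quadratic in its amplitude. If we subtract this change from the datum in advance, we get a new datum whose flow is almost the same as before at positive times. We start from a smooth flow much larger than $g_0$ and modify its datum in this way infinitely many times, until it reaches $g_0$.

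The iteration is a form of convex integration, in the tradition of \cite{Na,MS}. The use of decaying high frequency waves to produce a prescribed low frequency effect in a parabolic equation comes from the work on the Navier--Stokes equations by Coiculescu and Palasek \cite{CP}, Cheskidov, Dai and Palasek \cite{CDP}, and Cheskidov and Hou \cite{CH}. Here the equation is quasilinear, so that all the data must stay in a fixed compact set of metrics. They must also stay above $g_0$, in order to obtain iii), although $g_0$ is only measurable.

\subsubsection{Plane waves}

Let $\Sy_K$ be the set of symmetric $n\times n$ matrices with eigenvalues in $[K^{-1},K]$. We write $\langle\cdot\rangle$ for the mean value in $\theta\in\R/2\pi\mathbb Z$. A metric $W(\lambda\xi\cdot x,\lambda^2t)$ solves \eqref{rdt} on flat $\R^n$ if and only if $W(\theta,s)$ solves
\begin{equation}\label{cell}
W_s=W^{ab}\xi_a\xi_b\,W_{\theta\theta}+Q(W)(\xi\otimes W_\theta,\xi\otimes W_\theta).
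\end{equation}

\begin{proposition}\label{wave}
Given $K\ge1$ there are $\delta_*,\kappa,C>0$ such that, for $a\in\Sy_K$, $|\xi|=1$ and $H$ symmetric with $|H|\le\delta_*$, equation \eqref{cell} has a solution $W=a+w(a,H,\xi;\theta,s)$ with the following properties. The function $w$ is $C^3$ in all variables. Its derivatives of order $0$ to $3$ in $(a,H,\theta)$ are bounded by $Ce^{-\kappa s}$, and
\begin{equation}\label{wsmall}
|\partial_\theta^kw|\le C|H|e^{-\kappa s},\qquad 0\le k\le3.
\end{equation}
The value of $W$ at $s=0$ has the form
\begin{equation}\label{W0}
W_0(a,H,\xi;\theta)=a+H\cos\theta+\bar w(a,H,\xi),\qquad|\bar w|\le C|H|^2.
\end{equation}
\end{proposition}

\subsubsection{A Lyapunov function}

Replacing $a$ by $W_0$ may be viewed as one step of a random walk, with $\theta$ as the random variable. We need to steer this walk to a given metric $b$.

Let $n\ge3$ and $\mathbf d=n^{-1/2}(1,\dots,1)$. Fix $m\in(0,1)$ so close to $1$ that on the cone $\mathcal C=\{z\in\R^n:\mathbf d\cdot z>m|z|\}$ we have, for all $i$,
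\begin{equation}\label{cone}
z_i\ge\frac{|z|}{2\sqrt n}\qquad\text{and}\qquad z_i^2\le\frac25|z|^2 .
\end{equation}
This is possible because $1/n<2/5$. Given $R>0$, let $\vartheta$ be smooth on $[0,R)$, with $\vartheta'>0$, $\vartheta(\rho)=\rho$ for $\rho\le R/2$ and $\vartheta(\rho)\to\infty$ as $\rho\to R$. Set
\[
G(z)=\frac{|z|^2}{\mathbf d\cdot z-m|z|}\ \ge|z|\quad\text{on }\mathcal C,\qquad V=\vartheta\circ G\quad\text{on }\{G<R\}.
\]
For two scalar products $a$ and $b$, define $z=z(a,b)$, up to the order of its entries, by requiring the $e^{2z_i}$ to be the eigenvalues of $a$ with respect to $b$. Let $\U$ be the open set of pairs for which $z\in\mathcal C$ and $G(z)<R$. Since $G$ and $V$ are symmetric in the $z_i$, they define continuous functions $G(a,b)$ and $V(a,b)$ on $\U$. Moreover
\begin{equation}\label{between}
b\le a\le e^{2R}\,b\qquad\text{for }(a,b)\in\U .
\end{equation}

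\begin{proposition}\label{lyap}
Let $n\ge3$, let $R\ge R_0(n)$ and let $K\ge1$. There is $c_1>0$ such that, for every $(a,b)\in\U$ with $a\in\Sy_K$, one can find a unit covector $\xi$ and arbitrarily small $H\neq0$ for which $W_0=W_0(a,H,\xi;\cdot)$ satisfies
\begin{equation}\label{decrease}
\langle V(W_0,b)\rangle<V(a,b),\qquad\langle G(W_0,b)\rangle<G(a,b)-c_1|H|^2 .
\end{equation}
\end{proposition}

The function $V$ will force convergence to $g_0$, and $G$ will give the Carleson estimate. The assumption $n\ge3$ is used only in \eqref{cone} and in this proposition.

\subsubsection{Inserting a wave in a flow}

For a time-dependent tensor $u$ we set
\[
N_\tau(u)=[\nabla u]_\tau+\sup_{0<t\le\tau}\big(t^{1/2}\|\nabla u(t)\|_\infty+t\|\nabla^2u(t)\|_\infty\big).
\]
A smooth solution $g$ of \eqref{rdt} on $M\times(0,T]$, $T\le1$, is called \emph{admissible} if it is uniformly equivalent to $h$, has a limit $g(0)$ in $L^2$ as $t\to0$, and satisfies $N_\tau(g)\to0$ as $\tau\to0$.

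We fix a finite atlas of $M$. Each chart $\Omega$ is relatively compact in a larger chart, is identified with an open subset of $\R^n$, and is such that $h\in\Sy_2$ on $\Omega$. A function belongs to ${\rm VMO}(\R^n)$ if its mean oscillation on balls of radius $r$ tends uniformly to $0$ with $r$.

\begin{proposition}\label{insert}
Let $L\ge1$ and $K=2L$. There are $\delta_1,A_1>0$, depending only on $(M,h)$ and $L$, with the following property. Let $g$ be admissible on $(0,T]$ with $L^{-1}h\le g\le Lh$. Let $\chi\in{\rm VMO}(\R^n)$ have values in $[0,1]$ and compact support in a chart $\Omega$. Let $|\xi|=1$ and $|H|\le\delta_1$. Then for large $\lambda$ there is an admissible flow $g^\lambda$ on $(0,T]$ such that
\begin{itemize}
\item[a)] $g^\lambda(x,0)=W_0\big(g(x,0),\chi(x)H,\xi;\lambda\xi\cdot x\big)$ in $\Omega$, and $g^\lambda(0)=g(0)$ elsewhere;
\item[b)] $g^\lambda\to g$ smoothly on $M\times[\tau,T]$ as $\lambda\to\infty$, for every $\tau>0$;
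\item[c)] $\sup|g^\lambda-g|+N_T(g^\lambda-g)\le A_1|H|+o(1)$ as $\lambda\to\infty$;
\item[d)] uniformly in $\tau\le T$ and in the measurable set $B\subset M$,
\[
\int_0^\tau\!\!\int_B|\nabla g^\lambda|^2\le\int_0^\tau\!\!\int_B|\nabla g|^2+A_1|H|^2\int_B\chi^2+o(1).
\]
\end{itemize}
\end{proposition}

\subsubsection{Localization on measurable sets}

A given wave can be used only where $(g(0),g_0)$ is close to a given pair $(a,b)$. This set may have empty interior, which is why we allow cut-off functions in VMO.

\begin{lemma}\label{cutoff}
Let $E\subset\R^n$ be bounded and measurable, and let $\eta>0$. There is $\chi\in{\rm VMO}(\R^n)$ with values in $[0,1]$ which vanishes outside a compact subset of $E$ and satisfies $|E\setminus\{\chi=1\}|\le\eta$.
\end{lemma}

Statements of this kind go back to Garnett and Jones \cite{GJ} and Wolff \cite{Wo}. We include a short proof.

\subsection{Outline of the paper}

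In Section \ref{secwave} we construct the plane waves and compute their mean value. Propositions \ref{lyap} and \ref{insert} are proved in Sections \ref{seclyap} and \ref{secinsert}. Section \ref{secmain} contains the proofs of Lemma \ref{cutoff} and of the two theorems.

\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\section{Plane waves and their mean value}\label{secwave}

\subsection{Proof of Proposition \ref{wave}}

Set $\kappa=1/(2K)$ and $\mu=a^{ij}\xi_i\xi_j\ge2\kappa$. Let $\mathcal X^k$ be the space of functions $w(\theta,s)$, $s\ge0$, with values in symmetric matrices, such that $e^{\kappa s}w$ is bounded in the parabolic H\"older space of order $k+\frac12$. Let $\mathcal Y$ be the space of $C^{6,1/2}$ functions of $\theta$ with mean zero. The linear map
\[
w\longmapsto\big(w_s-\mu w_{\theta\theta},\ w(\cdot,0)-\langle w(\cdot,0)\rangle\big)
\]
is an isomorphism from $\mathcal X^6$ onto $\mathcal X^4\times\mathcal Y$. Indeed, if the first component is $f$, the mean of $w$ must be $-\int_s^\infty\langle f\rangle$. The remaining part of $w$ solves an initial value problem for the heat equation with data of mean zero. It decays like $e^{-\kappa s}$ in $L^2$ because $\mu>\kappa$, and hence in H\"older norms by Schauder estimates on unit time intervals.

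Equation \eqref{cell} reads $w_s-\mu w_{\theta\theta}=\mathcal N(a,\xi,w)$. For $w$ small in $\mathcal X^6$, the map $\mathcal N$ is smooth with values in $\mathcal X^4$, and it vanishes to second order at $w=0$. We impose $w(\cdot,0)-\langle w(\cdot,0)\rangle=H\cos\theta$. Since $(a,\xi)$ ranges over a compact set, the implicit function theorem gives $\delta_*>0$ and, for $|H|\le\delta_*$, a solution which is unique in a fixed small ball of $\mathcal X^6$. It depends smoothly on $(a,H,\xi)$, and
\begin{equation}\label{expand}
w=e^{-\mu s}H\cos\theta+O(|H|^2)\quad\text{in }\mathcal X^6 .
\end{equation}
All the assertions follow. \qed

\subsection{Diagonal waves}

For $j\in\{1,\dots,n\}$ and $\alpha\in\R^n$, consider the constant coefficient operator on $\R^n$
\begin{equation}\label{gen}
\Lc_{j,\alpha}\Phi=D^2\Phi(\alpha,\alpha)-2\alpha_j\,\alpha\cdot D\Phi-\big(|\alpha|^2-2\alpha_j^2\big)\,\partial_j\Phi .
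\end{equation}

\begin{lemma}\label{drift}
Let $a\in\Sy_K$, and let $y$ be linear coordinates in which $a$ is the identity. Let $\xi$ be a multiple of $dy_j$ and let $H=2\delta\diag(\alpha)$ in these coordinates. For small $\delta$ we have $W_0=\diag(e^{2\zeta_i(\theta)})$, and for every $\Phi$ smooth near a point $z\in\R^n$,
\[
\langle\Phi(z+\zeta)\rangle=\Phi(z)+\frac{\delta^2}{4}\,\Lc_{j,\alpha}\Phi(z)+O(\delta^3).
\]
\end{lemma}

\begin{proof}
Equation \eqref{cell} is invariant under linear changes of coordinates. The reflections $y_i\mapsto-y_i$, $i\ne j$, preserve $a$, $\xi$ and $H$. By uniqueness they preserve $W$, so that $W=\diag(W_1,\dots,W_n)$. After rescaling $s$ we may assume $\xi=dy_j$. Denoting $\partial_\theta$ by a prime, we get from \eqref{Q}
\[
Q_{ii}=-\frac{(W_i')^2}{W_jW_i}\quad(i\ne j),\qquad Q_{jj}=\frac12\sum_p\Big(\frac{W_p'}{W_p}\Big)^2-2\Big(\frac{W_j'}{W_j}\Big)^2 .
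\]
With $W_i=e^{2\zeta_i(\theta,s)}$, equation \eqref{cell} becomes
\[
\zeta_s=e^{-2\zeta_j}\Big(\zeta''+\big(|\zeta'|^2-2(\zeta_j')^2\big)\mathbf e_j\Big),
\]
where $\mathbf e_j$ is the $j$-th basis vector. Integrating by parts in $\theta$,
\[
\frac{d}{ds}\langle\zeta\rangle=\Big\langle e^{-2\zeta_j}\Big(2\zeta_j'\,\zeta'+\big(|\zeta'|^2-2(\zeta_j')^2\big)\mathbf e_j\Big)\Big\rangle .
\]
By \eqref{expand}, $\zeta=\delta\alpha e^{-s}\cos\theta+O(\delta^2)$, and the remainder decays exponentially together with its $\theta$-derivative. Since $\int_0^\infty e^{-2s}\langle\sin^2\theta\rangle\,ds=\frac14$, integration over $s\in(0,\infty)$ gives
\[
\langle\zeta(\cdot,0)\rangle=-\frac{\delta^2}{4}\Big(2\alpha_j\alpha+\big(|\alpha|^2-2\alpha_j^2\big)\mathbf e_j\Big)+O(\delta^3).
\]
At $s=0$ we also have $\langle\zeta\otimes\zeta\rangle=\frac12\delta^2\alpha\otimes\alpha+O(\delta^3)$. We conclude by Taylor's formula.
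\end{proof}

\section{Proof of Proposition \ref{lyap}}\label{seclyap}

\subsection{Choosing the wave}

\begin{lemma}\label{choice}
There are $R_0,c>0$, depending only on $n\ge3$, such that for $R\ge R_0$ and every $z\in\mathcal C$ with $G(z)<R$ one can find $j$ and $\alpha\ne0$ with
\[
\Lc_{j,\alpha}G(z)\le-c|\alpha|^2\qquad\text{and}\qquad\Lc_{j,\alpha}V(z)<0 .
\]
\end{lemma}

\begin{proof}
Set $r=|z|$, $\hat z=z/r$ and $\rho=G(z)$.

\smallskip\noindent\emph{Case 1: $\rho<R/2$.} Here $V=G$ near $z$, and we take $\alpha=z$. Since $G$ is homogeneous of degree one, $D^2G(z,z)=0$ and $z\cdot DG=G>0$. As all $z_i$ are positive, $\partial_jG(z)>0$ for some $j$. By \eqref{cone} and \eqref{gen},
\[
\Lc_{j,z}G(z)\le-2z_jG(z)\le-|z|^2/\sqrt n .
\]

\smallskip\noindent\emph{Case 2: $\rho\ge R/2$.} We use a direction tangent to the level set of $G$. We have
\[
G(y)-\rho=\frac{\rho}{\mathbf d\cdot y-m|y|}\,\Psi(y),\qquad\Psi(y)=\frac{|y|^2}{\rho}+m|y|-\mathbf d\cdot y .
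\]
At $y=z$ the function $\Psi$ vanishes, and the factor in front of it equals $\rho^2/r^2\ge1$. Let $\nu=D\Psi(z)=(m+2r/\rho)\hat z-\mathbf d$. If $\alpha\cdot\nu=0$, then at $z$
\[
\Lc_{j,\alpha}G=\frac{\rho^2}{r^2}\,\Lc_{j,\alpha}\Psi,\qquad\Lc_{j,\alpha}V=\vartheta'(\rho)\,\Lc_{j,\alpha}G,
\]
and
\begin{equation}\label{LPsi}
\Lc_{j,\alpha}\Psi=\frac mr\big(|\alpha|^2-(\alpha\cdot\hat z)^2\big)+\frac2\rho|\alpha|^2-\big(|\alpha|^2-2\alpha_j^2\big)\nu_j .
\end{equation}
It is therefore enough to make \eqref{LPsi} smaller than $-c|\alpha|^2$ for some $\alpha\perp\nu$.

The definition of $G$ gives $\mathbf d\cdot\hat z=m+r/\rho\le1$. Hence
\[
\nu\cdot\hat z=r/\rho>0,\qquad|\nu|^2=1-m(m+2r/\rho)\ge(1-m)^2 .
\]
Let $\nu_j$ be the largest entry of $\nu$. From $\nu\cdot\hat z>0$ and \eqref{cone} we get $\nu_j>0$ and $\sum_i\nu_i^-\le2n\nu_j$, so that $|\nu|\le3n\nu_j$. Thus
\[
\nu_j\ge c_0\equiv\frac{1-m}{3n}.
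\]

If $r\ge4/c_0$, take a unit vector $\alpha$ with $\alpha\cdot\nu=0$ and $\alpha_j=0$. It exists since $n\ge3$. Then \eqref{LPsi} is at most $c_0/4+4/R-c_0\le-c_0/2$ for $R\ge16/c_0$.

If $r<4/c_0$, take $\alpha=\hat z-(r/\rho)\,\nu/|\nu|^2$. Then $\alpha\cdot\nu=0$ and $|\alpha-\hat z|\le r/(\rho(1-m))$. The first term in \eqref{LPsi} is at most $r/(\rho(1-m))^2$. As $R\to\infty$, uniformly in $z$, the first two terms tend to $0$, $|\alpha|$ tends to $1$, and $|\alpha|^2-2\alpha_j^2\ge\frac15-o(1)$ by \eqref{cone}. So \eqref{LPsi} is at most $-c_0|\alpha|^2/10$ for $R\ge R_0(n)$.
\end{proof}

\subsection{Proof of Proposition \ref{lyap} completed}

Choose linear coordinates in which $a$ is the identity and $b=\diag(e^{-2z_i})$. Take $j$ and $\alpha$ from Lemma \ref{choice}, and then $\xi$ and $H$ as in Lemma \ref{drift}. We have $z(W_0,b)=z+\zeta$ and, in the original coordinates, $|H|\le2K\delta|\alpha|$. Lemma \ref{drift}, applied to $V$ and to $G$, gives \eqref{decrease} for all small $\delta>0$, with $c_1=c/(32K^2)$. \qed

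\section{Proof of Proposition \ref{insert}}\label{secinsert}

\subsection{Introductory remarks}

In this section constants depend only on $(M,h)$ and $L$. Covering a ball by smaller ones, we see that for $\tau\le\tau'\le1$
\begin{equation}\label{cover}
[F\,\mathbf 1_{\{t\le\tau\}}]_{\tau'}\le C[F]_\tau .
\end{equation}
We use the classical local existence and continuous dependence results for \eqref{rdt} with regular data, and the following consequence of the linear theory in \cite{LSU}.

\begin{lemma}\label{reg}
Let $g$ solve \eqref{rdt} on $M\times(\sigma,\tau)$, $0\le\sigma<\tau\le1$, with $L^{-1}h\le g\le Lh$ and $t^{1/2}|\nabla g|\le2$. Then $t^{k/2}|\nabla^kg|\le C_k$ for $t\ge2\sigma$ and all $k$. Suppose moreover that $\sigma>0$ and that $g$ is the classical solution issued from a $C^3$ metric $g(\sigma)$ with $\sigma^{k/2}|\nabla^kg(\sigma)|\le1$ for $k=1,2,3$. Then $t|\nabla^2g|\le C$ on $[\sigma,\tau)$, and $g$ extends beyond $\tau$.
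\end{lemma}

\begin{proof}
Rescale coordinates parabolically by $\sqrt{t_0}$ around a point $(x_0,t_0)$. On a cylinder of unit size each component of $g$ solves a scalar uniformly parabolic equation with bounded right-hand side, both in divergence and in non-divergence form. By the De Giorgi--Nash estimate $g$, and hence the coefficients, are H\"older continuous. The $W^{2,1}_p$ estimate then makes $\nabla g$ H\"older continuous, and Schauder estimates bound $g$ in $C^{2,\gamma}$ for some $\gamma>0$. In the second situation these bounds hold up to $t=\sigma$, and they allow the solution to be continued. Higher interior bounds follow by differentiating the equation.
\end{proof}

By interpolation, an admissible flow therefore satisfies $t^{k/2}\|\nabla^kg(t)\|_\infty\to0$ as $t\to0$, for every $k\ge1$.

\subsection{From approximate solutions to solutions}

The next lemma combines the norms of \cite{KL} with a local $L^2$ estimate for the difference of two metrics, of the type used in \cite{DSS}.

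\begin{lemma}\label{stab}
There is $\delta_0>0$ with the following property. Let $\tilde g$ be of class $C^3$ on $M\times(0,\tau]$, $\tau\le1$, with
\[
L^{-1}h\le\tilde g\le Lh,\qquad N_\tau(\tilde g)\le\delta_0,\qquad t^{3/2}|\nabla^3\tilde g|\le1 .
\]
Suppose that $\partial_t\tilde g-\mathcal P(\tilde g)=f+\dv F$, with $f$ continuous and $F$ of class $C^1$. Set
\[
\E(\tau')=\sup_{t\le\tau'}t\,\|f+\dv F\|_\infty+[F]_{\tau'}+\big[|f|^{1/2}\big]_{\tau'}^2,
\]
and assume $\E(\tau)\le\delta_0$. Then \eqref{rdt} has a smooth solution $g$ on $M\times(0,\tau]$, with $t^{k/2}|\nabla^kg|\le C_k$, such that for all $\tau'\le\tau$
\begin{equation}\label{close}
\sup_{t\le\tau'}|g-\tilde g|+N_{\tau'}(g-\tilde g)\le C\,\E(\tau')^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\sigma<\tau$ let $g$ be the solution with $g(\sigma)=\tilde g(\sigma)$, and let $v=g-\tilde g$. We work on an interval $[\sigma,t_*]$, with $t_*\le\tau'\le\tau$, on which $g$ exists and
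\begin{equation}\label{boot}
S\equiv\sup|v|\le\varepsilon_0,\qquad t^{1/2}|\nabla g|\le2 .
\end{equation}
Here $\varepsilon_0\le1/(2L)$ is fixed below. We write $\E=\E(\tau')$. Putting \eqref{shi} in divergence form, we find
\begin{equation}\label{eqv}
\partial_tv-\nabla_a(g^{ab}\nabla_bv)=\dv(Y-F)+P-f,
\end{equation}
where $Y^a=(g^{ab}-\tilde g^{ab})\nabla_b\tilde g$ and
\[
|Y|\le C|v||\nabla\tilde g|,\qquad|P|\le C\big(|v||\nabla\tilde g|^2+|\nabla\tilde g||\nabla v|+|\nabla v|^2+|v|\big).
\]

\smallskip\noindent\emph{Energy estimate.} Let $x_0\in M$, $r^2\le\tau'$ and $\varphi=\exp(-d_h(\cdot,x_0)/r)$, so that $|\nabla\varphi|\le\varphi/r$. We test \eqref{eqv} with $\varphi v$. We fix $\varepsilon_0$ so small that the term $C|v||\nabla v|^2$ is absorbed by ellipticity. Young's inequality then gives
\[
\frac{d}{dt}\int\varphi|v|^2+c\int\varphi|\nabla v|^2\le\frac{C}{r^2}\int\varphi|v|^2+C\int\varphi\big(S^2|\nabla\tilde g|^2+|F|^2+S|f|\big).
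\]
The ball $B(x_0,ir)$ is covered by $Ci^n$ balls of radius $r$, and $\varphi$ decays exponentially. So the integral of the last term over $t\le r^2$ is at most $Cr^n(\delta_0^2S^2+\E^2+S\E)$. By Gronwall's lemma, for $\sigma\le t\le\min(r^2,t_*)$,
\begin{equation}\label{energy}
\int_{B(x_0,r)}|v(t)|^2+\int_\sigma^t\!\!\int_{B(x_0,r)}|\nabla v|^2\le Cr^n\big(\delta_0^2S^2+\E^2+S\E\big).
\end{equation}

\smallskip\noindent\emph{Pointwise estimate.} By \eqref{boot} and the assumptions on $\tilde g$, the right-hand side of \eqref{eqv} is bounded by $C(|v|/t+|\nabla v|/\sqrt t)+\E/t$. Hence $\Theta=|v|^2+\E^2$ satisfies
\[
\partial_t\Theta-\nabla_a(g^{ab}\nabla_b\Theta)\le C\,\Theta/t .
\]
This remains true in the weak sense on $(0,t_*]$ if we set $g=\tilde g$ for $t<\sigma$. Let $r^2\in[\sigma,t_*]$. Moser's local bound for nonnegative subsolutions \cite{Mo} estimates $\Theta(x_0,r^2)$ by a constant times the mean of $\Theta$ over $B(x_0,r)\times[r^2/2,r^2]$. With \eqref{energy} we obtain $S^2\le C(\delta_0^2S^2+\E^2+S\E)$. For $\delta_0$ small, this gives
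\[
S\le C\E .
\]

\smallskip\noindent\emph{Conclusion.} Lemma \ref{reg} gives $t|\nabla^2v|\le C$, so that $t^{1/2}|\nabla v|\le C\E^{1/2}$ by interpolation. For $\delta_0$ small both inequalities in \eqref{boot} are thus strictly improved. By Lemma \ref{reg} and continuity, $g$ exists on $[\sigma,\tau]$ and the estimates hold with $t_*=\tau'$, for every $\tau'\in(\sigma,\tau]$.

Now let $\sigma\to0$. By Lemma \ref{reg} a subsequence converges smoothly on compact subsets of $M\times(0,\tau]$. For the limit, $\sup_{t\le\tau'}|v|+[\nabla v]_{\tau'}\le C\E(\tau')$ and $t^{3/2}|\nabla^3v|\le C$. Interpolation gives \eqref{close}.
\end{proof}

\subsection{The approximate solution}

Let $g,\chi,\xi,H$ be as in Proposition \ref{insert}. Fix an even mollifier $\phi\ge0$ supported in the unit ball. For a function $\psi$ on $\R^n$ write $\psi_{(t)}=t^{-n/2}\psi(\cdot/\sqrt t)$. Let $\chi_t=\chi*\phi_{(t)}$. Then
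\[
\partial_t\chi_t=\dv\big(t^{-1/2}\chi*\psi_{(t)}\big),\qquad\psi(x)=-\tfrac12x\,\phi(x).
\]
For any $\psi$ which is smooth, supported in the unit ball and of mean zero, we have
\begin{equation}\label{vmo}
\|\chi*\psi_{(t)}\|_\infty\to0\ \text{ as }t\to0,\qquad\big[t^{-1/2}\chi*\psi_{(t)}\big]_\tau\to0\ \text{ as }\tau\to0 .
\end{equation}
The first limit follows from the definition of VMO. For the second, apply Plancherel's theorem to $(\chi-\bar\chi)\mathbf 1_{B}$, where $B$ is the concentric ball of double radius and $\bar\chi$ is the mean of $\chi$ on $B$.

We work in the chart $\Omega$, denote coordinate derivatives by $D$, and gather the slowly varying quantities in $p=(g,\chi_tH)$. By \eqref{shi} and the formula for $\partial_t\chi_t$,
\begin{equation}\label{pt}
\partial_tp=D_aF_0^a+O(q^2),\qquad\text{where }F_0^a=\big(g^{ab}D_bg,\ t^{-1/2}(\chi*\psi^a_{(t)})H\big),\quad q=1+|Dp|+|F_0| .
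\end{equation}
We extend $q$ by $0$ outside $\Omega$. By admissibility and \eqref{vmo}, there is a nondecreasing function $\omega$ with $\omega(0^+)=0$ such that
\begin{equation}\label{modulus}
[q]_t+t^{1/2}q+t|\partial_tp|+t|D^2p|+t^{3/2}|D^3p|\le\omega(t).
\end{equation}

Let $\delta_0$ be the constant of Lemma \ref{stab} for $2L$. We fix $\tau>0$, independent of $\lambda$, so small that $\omega(\tau)\le1$, $N_\tau(g)\le\delta_0/2$, and that for $t\le\tau$ we have $t^{3/2}|\nabla^3g|\le\frac12$ and the $\sqrt t$-neighbourhood of ${\rm supp}\,\chi$ is relatively compact in $\Omega$. On $M\times(0,\tau]$ define
\[
\tilde g=g+u,\qquad u(x,t)=w\big(p(x,t),\xi;\lambda\xi\cdot x,\lambda^2t\big),\qquad\beta(t)=e^{-\kappa\lambda^2t}.
\]
By \eqref{wsmall}, $u$ vanishes where $\chi_t$ does, and we extend it by $0$. As $\lambda\to\infty$,
\begin{equation}\label{vanish}
\sup_{t\le\tau}\beta^{1/2}\omega\to0,\qquad[\beta^{1/2}q]_\tau\to0,\qquad[\lambda\beta^{1/2}]_\tau\le C .
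\end{equation}
For the first two limits we split the time interval at $t=1/\lambda$. Before this time we use \eqref{modulus} and \eqref{cover}, and after it $\beta\le e^{-\kappa\lambda}$.

\smallskip\noindent\emph{Size of $u$.} By the chain rule and Proposition \ref{wave},
\begin{equation}\label{gradu}
|u|\le C|H|\beta,\qquad|\nabla u|\le C\lambda\beta|H|\chi_t+C\beta q .
\end{equation}
In $\nabla^ku$, $k\le3$, the term in which all derivatives fall on the phase is $O(\lambda^k\beta|H|)$. Every other term, once multiplied by $t^{k/2}$, is $O(\beta^{1/2}\omega)$. Therefore
\begin{equation}\label{sizeu}
\sup|u|+N_\tau(u)+\sup t^{3/2}|\nabla^3u|\le C|H|+o(1)\quad\text{as }\lambda\to\infty .
\end{equation}
The same bounds show that $N_{\tau'}(u)\to0$ as $\tau'\to0$, for fixed $\lambda$.

\smallskip\noindent\emph{The error.} In coordinates, $\mathcal P(g)$ equals $g^{ab}D_aD_bg+Q(g)(Dg,Dg)$ plus a smooth function of $(x,g,Dg)$ which is affine in $Dg$. We have
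\begin{align*}
\partial_tu&=\lambda^2w_s+w_p\,\partial_tp,\qquad Du=\lambda\,\xi\otimes w_\theta+w_p\,Dp,\\
D^2u&=\lambda^2\,\xi\otimes\xi\otimes w_{\theta\theta}+w_p\,D^2p+O\big(\beta(\lambda q+q^2)\big).
\end{align*}
We insert this in $\partial_t\tilde g-\mathcal P(\tilde g)$ and subtract the equation for $g$. The terms in $\lambda^2$ cancel by \eqref{cell}, and there remains
\begin{equation}\label{error}
\partial_t\tilde g-\mathcal P(\tilde g)=w_p\,\partial_tp-\tilde g^{ab}\,w_p\,D_aD_bp-(\tilde g^{ab}-g^{ab})D_aD_bg+O\big(\beta(\lambda q+q^2)\big).
\end{equation}
By \eqref{modulus}, this is bounded by $C\beta^{1/2}\omega(t)/t$.

In the first three terms of \eqref{error}, the coefficients of $\partial_tp$ and $D^2p$ are $O(\beta)$, and their space derivatives are $O(\beta(\lambda+q))$. Using \eqref{pt} and Leibniz's rule, we may therefore write \eqref{error} as $f+\dv F$ with
\[
|F|\le C\beta q,\qquad|f|\le C\beta(\lambda q+q^2).
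\]
The tensor $F$ is supported in the $\sqrt t$-neighbourhood of ${\rm supp}\,\chi$. Its coordinate and covariant divergences differ by $O(|F|)$, which we include in $f$. By the Cauchy--Schwarz inequality, for $\tau'\le\tau$,
\[
\E(\tau')\le C\sup_{t\le\tau'}\beta^{1/2}\omega+C\,[\beta^{1/2}q]_{\tau'}\big(1+[\lambda\beta^{1/2}]_{\tau'}\big).
\]
In view of \eqref{modulus} and \eqref{vanish}, we have proved
\begin{equation}\label{smallerror}
\E(\tau)\to0\ \text{ as }\lambda\to\infty,\qquad\text{and}\qquad\E(\tau')\le C\omega(\tau').
\end{equation}

\subsection{Proof of Proposition \ref{insert} completed}

If $\delta_1$ is small, \eqref{sizeu} and \eqref{smallerror} show that Lemma \ref{stab} applies to $\tilde g$ for large $\lambda$. Let $g^\lambda$ be the solution it provides on $(0,\tau]$.

For fixed $\lambda$, \eqref{close} and \eqref{smallerror} give $N_{\tau'}(g^\lambda)\to0$ as $\tau'\to0$, and $\|g^\lambda(t)-\tilde g(t)\|_\infty\to0$ as $t\to0$. Since $g(t)\to g(0)$ and $\chi_t\to\chi$ in $L^2$, the flow $g^\lambda$ is admissible and satisfies a).

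As $\lambda\to\infty$, we have $g^\lambda\to g$ uniformly on $M\times[\tau',\tau]$ for every $\tau'>0$. All derivatives are bounded there, so the convergence is smooth. By continuous dependence on the value at time $\tau$, the flow $g^\lambda$ extends to $(0,T]$ for large $\lambda$, and b) holds. Assertion c) follows from \eqref{close}, \eqref{sizeu}, \eqref{cover} and b).

Finally, by \eqref{close}, \eqref{vanish}, \eqref{gradu} and b),
\[
|\nabla g^\lambda|\le|\nabla g|+U_\lambda+U'_\lambda,\qquad U_\lambda=C\lambda\beta|H|\chi_t\mathbf 1_{\{t\le\tau\}},
\]
where $U_\lambda'\to0$ in $L^2(M\times(0,T))$. The functions $U_\lambda$ are bounded in $L^2$ and concentrate at $t=0$, whereas $\nabla g\in L^2$. Hence $\iint U_\lambda|\nabla g|\to0$. Since $\int_0^\infty\lambda^2\beta^2\,dt=1/(2\kappa)$ and $\chi_t\to\chi$ in $L^2$, we also have $\int_0^T\!\int_BU_\lambda^2\le C|H|^2\int_B\chi^2+o(1)$, uniformly in $B$. This proves d). \qed

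\section{Proofs of Theorems \ref{main} and \ref{ricci}}\label{secmain}

\subsection{Proof of Lemma \ref{cutoff}}

We first show that for every $\epsilon>0$ there is $\sigma(\epsilon)>0$ with the following property: if $K$ is compact and $|K|<\sigma(\epsilon)$, there is $\varphi\in C_c^\infty(\R^n)$ with
\[
\varphi\ge0,\qquad\varphi=1\text{ on }K,\qquad\|\varphi\|_{\rm BMO}+\|\varphi\|_{L^1}\le\epsilon .
\]
Take a bounded open set $O\supset K$ with $|O|<\sigma$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. By the theorem of Coifman and Rochberg \cite{CR}, $\|\log\mathcal M\mathbf 1_O\|_{\rm BMO}\le C(n)$. For $\gamma>0$, the function $(1+\gamma\log\mathcal M\mathbf 1_O)_+$ equals $1$ on $O$, has bounded support and has BMO norm at most $C\gamma$. Its $L^1$ norm is at most $Ce^{1/\gamma}\sigma$, by the weak type estimate for $\mathcal M$. We choose $\gamma$ small, then $\sigma$ small, and mollify.

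Now take $K\subset E$ compact with $|E\setminus K|\le\eta/2$, and set $\epsilon_j=2^{-j-2}\eta$ for $j\ge1$. Choose a bounded open set $O\supset K$ with $|O\setminus K|<\sigma(\epsilon_1)$. The open set $O\setminus K$ is a countable union of non-overlapping closed cubes. Grouping them in consecutive finite blocks, we write it as a union of compact sets $K_j$ with $|K_j|<\sigma(\epsilon_j)$. Let $\varphi_j$ be the corresponding functions and $\Phi=\sum_j\varphi_j$. Then $\Phi\ge1$ on $O\setminus K$ and $|\{\Phi>\frac12\}|\le\eta/2$. Moreover $\Phi\in{\rm VMO}$, because the series converges in BMO. If $\zeta$ is continuous and $\mathbf 1_K\le\zeta\le\mathbf 1_O$, the function $\chi=\zeta\min\{1,(2-2\Phi)_+\}$ has the required properties. \qed

\subsection{Admissible flows near the initial time}

Let $(\zeta_i)$ be a partition of unity subordinate to the atlas. For a function or tensor $a$ and small $t$, set $\A_ta=\sum_i\zeta_i\,(a*\phi_{(t)})$, the $i$-th convolution being taken in the $i$-th chart. The operator $\A_t$ is linear and preserves inequalities between symmetric $2$-tensors, and $\A_th\to h$ uniformly as $t\to0$.

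\begin{lemma}\label{average}
If $g$ is admissible, then $\|g(t)-\A_tg(0)\|_\infty\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
In a chart, $\partial_tg=D_a(g^{ab}D_bg)+O(1+|Dg|^2)$. We convolve with $\phi_{(t)}$ and integrate in time over $(0,t)$. With $\varrho=[\nabla g]_t+\sqrt t$, we get $|(g(t)-g(0))*\phi_{(t)}|\le C(\varrho+\varrho^2)$ on ${\rm supp}\,\zeta_i$. Moreover $|g(t)-g(t)*\phi_{(t)}|\le\sqrt t\,\|Dg(t)\|_\infty$. Both bounds tend to $0$.
\end{proof}

\subsection{The iteration}

\noindent\emph{The first flow.} The vector $z(e^{2s}h,g_0)$ lies in the cube with centre $(s,\dots,s)$ and side $\log\Lambda$. Fix $s_0$ so that these cubes, for $s\in[s_0,s_0+1]$, are contained in a compact subset of $\mathcal C$. Fix $R\ge R_0$ larger than the maximum of $G$ on that subset, and set $L=4\Lambda e^{2R}$ and $K=2L$. This determines $c_1$, $\delta_1$ and $A_1$.

For some $s\in[s_0,s_0+1]$, let $g^1$ be the classical solution with datum $e^{2s}h$. Choose $T\le1$, independent of $s$, so that on $[0,T]$ this solution stays within a factor $2$ of its datum and $N_T(g^1)\le1$. Fix $0<\varepsilon\le1/(12\Lambda)$, and set $\varepsilon_k=2^{-k}\varepsilon$ and $t_0=T$.

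We construct admissible flows $g^k$ on $(0,T]$ such that
\begin{equation}\label{ind}
L^{-1}h\le g^k\le Lh\qquad\text{and}\qquad(g^k(0),g_0)\in\U\ \text{ a.e.}
\end{equation}
We denote by $z_k$, $G_k$ and $V_k$ the values of $z$, $G$ and $V$ at $(g^k(0),g_0)$. The function $V_1$ is bounded. The steps $k\to k+1$ are grouped in rounds $i=1,2,\dots$

\medskip\noindent\emph{The waves of round $i$.} The set
\[
\mathcal K_i=\{(a,b)\in\U\cap(\Sy_K\times\Sy_K):\ |z(a,b)|\ge1/i,\ V(a,b)\le i\}
\]
is compact. By Proposition \ref{lyap} and continuity, it is covered by finitely many relatively open sets $O$, each of which comes with a pair $(\xi,H)$ such that
\[
|H|\le\min\{\delta_1,\ \varepsilon/A_1,\ 1/i\}
\]
and the following holds for $(a,b)\in O$. For all $\rho\in[0,1]$ and all $\theta$, the pair $(W_0(a,\rho H,\xi;\theta),b)$ belongs to $\U$ and has $V\le2i$. For $\rho=1$ we have, with a constant $\gamma_i>0$,
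\begin{equation}\label{gain}
\langle V(W_0,b)\rangle\le V(a,b)-\gamma_i,\qquad\langle G(W_0,b)\rangle\le G(a,b)-c_1|H|^2 .
\end{equation}
Round $i$ goes on as long as $|\{|z_k|\ge1/i,\ V_k\le i\}|>1/i$. In that case there are a chart $\Omega$ and one of the sets $O$ for which
\[
E_k=\{x\in\Omega:\ (g^k(x,0),g_0(x))\in O\}
\]
has measure at least $\sigma_i$, where $\sigma_i>0$ does not depend on $k$. Let $(\xi_k,H_k)$ be the pair attached to $O$.

\medskip\noindent\emph{The step $k\to k+1$.} By Lemma \ref{average}, we may first choose $t_k\le\min\{t_{k-1}/2,\varepsilon\}$ so that, for $t\le t_k$, we have $\frac12h\le\A_th\le2h$ and
\begin{equation}\label{tk}
N_{t_k}(g^k)+\|g^k(t)-\A_tg^k(0)\|_\infty+\|g^k(t)-g^k(0)\|_{L^2}\le\varepsilon_k .
\end{equation}
Next we take $\chi$ from Lemma \ref{cutoff}, for the set $E_k$ and a small $\eta$. We set $g^{k+1}=g^\lambda$, the flow given by Proposition \ref{insert} for $g^k$, $\chi$, $\xi_k$ and $H_k$. By a), $(g^{k+1}(0),g_0)\in\U$ almost everywhere.

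We claim that if $\eta$ is small, and then $\lambda$ is large, the following inequalities hold for every ball $B$, including $M$ itself, and every $\tau\le T$:
\begin{align}
\|g^{k+1}-g^k\|_{C^{k+1}(M\times[t_k,T])}&\le\varepsilon_k,\label{s1}\\
\sup|g^{k+1}-g^k|+N_T(g^{k+1}-g^k)&\le A_1|H_k|+\varepsilon_k,\label{s2}\\
\int_0^\tau\!\!\int_B|\nabla g^{k+1}|^2&\le\int_0^\tau\!\!\int_B|\nabla g^k|^2+A_1|H_k|^2|B\cap E_k|+\varepsilon_kt_k^{n/2},\label{s3}\\
\int_BG_{k+1}&\le\int_BG_k-c_1|H_k|^2|B\cap E_k|+\varepsilon_kt_k^{n/2},\label{s4}\\
\int_MV_{k+1}&\le\int_MV_k-\tfrac12\gamma_i\sigma_i,\label{s5}\\
\|g^{k+1}(0)-g_0\|_{L^2}^2&\le\|g^k(0)-g_0\|_{L^2}^2+C|H_k|^2|E_k|+\varepsilon_k .\label{s6}
\end{align}
The first three follow from b), c) and d).

For the others, let $\Psi(x,\theta)$ be bounded, measurable in $x$ and continuous in $\theta$. By the Riemann--Lebesgue lemma, $\Psi(x,\lambda\xi_k\cdot x)$ converges weakly-$*$ in $L^\infty$ to $\langle\Psi(x,\cdot)\rangle$. The integrals over balls converge uniformly, since the indicator functions of balls form a precompact subset of $L^1$. We apply this on $E_k$, outside which the datum is unchanged. On $\{\chi=1\}$ we use \eqref{gain}. The rest of $E_k$ has measure $O(\eta)$, and there $G_{k+1}\le R$ and $V_{k+1}\le2i$. This gives \eqref{s4} and \eqref{s5}. Inequality \eqref{s6} follows in the same way from \eqref{W0}, because $\langle\cos\theta\rangle=0$.

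It remains to check the first condition in \eqref{ind}. Let $l\le k$, and let $t\in[t_{l+1},t_l]$ if $l<k$, or $t\in(0,t_k]$ if $l=k$. By \eqref{s1} and \eqref{s2},
\begin{equation}\label{window}
\sum_{j=0}^2t^{j/2}\|\nabla^j(g^{k+1}-g^l)(t)\|_\infty\le A_1|H_l|+2\varepsilon_l .
\end{equation}
With \eqref{tk}, this puts $g^{k+1}(t)$ within $3\varepsilon$ of $\A_tg^l(0)$. For $t\ge t_1$, it is within $\varepsilon$ of $g^1(t)$. By \eqref{between}, both $\A_tg^l(0)$ and $g^1(t)$ lie between $(2\Lambda)^{-1}h$ and $2\Lambda e^{2R}h$. As $3\varepsilon\le1/(4\Lambda)$, \eqref{ind} holds for $k+1$.

\medskip\noindent\emph{Convergence of the data.} By \eqref{s5}, each round has finitely many steps. At the end of round $i$, Markov's inequality gives
\[
|\{|z_k|\ge1/i\}|\le\frac1i\Big(1+\int_MV_1\Big).
\]
Since $z_k\ne0$ almost everywhere, the total number of steps is infinite, and so $H_k\to0$. By \eqref{between}, we also get $\liminf_k\|g^k(0)-g_0\|_{L^2}=0$. Inequality \eqref{s4} with $B=M$ shows that $\sum_k|H_k|^2|E_k|<\infty$. The errors in \eqref{s6} are thus summable, and therefore
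\begin{equation}\label{dataconv}
g^k(0)\to g_0\quad\text{in }L^2(M).
\end{equation}

\subsection{Proof of Theorem \ref{main} completed}

By \eqref{s1}, the flows $g^k$ converge smoothly on compact subsets of $M\times(0,T]$ to a solution $g$ of \eqref{rdt}, with $L^{-1}h\le g\le Lh$. Letting $k\to\infty$ in \eqref{window}, we get for $t\in[t_{l+1},t_l]$
\begin{equation}\label{final}
\sum_{j=0}^2t^{j/2}\|\nabla^j(g-g^l)(t)\|_\infty\le A_1|H_l|+2\varepsilon_l,
\end{equation}
and the right-hand side tends to $0$ as $l\to\infty$.

\medskip\noindent\emph{Proof of ii) and iv).} By \eqref{tk}, \eqref{dataconv} and \eqref{final}, $g(t)\to g_0$ in $L^2$. Since $g$ is bounded, ii) follows. Inequalities \eqref{tk} and \eqref{final} also give $t\|\nabla g(t)\|_\infty^2+t\|\nabla^2g(t)\|_\infty\to0$, which implies iv).

\medskip\noindent\emph{Proof of i).} By \eqref{tk}, \eqref{s1}, \eqref{final} and the choice of $T$, we have $t^{1/2}|\nabla g|\le2$. The pointwise bounds follow from Lemma \ref{reg}.

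For the Carleson estimate, let $B=B(x,r)$ with $r^2\le T$, and set
\[
J_k=r^{-n}\Big(\int_0^{r^2}\!\!\int_B|\nabla g^k|^2+\frac{A_1}{c_1}\int_BG_k\Big).
\]
Since $G_k\le R$, there is a constant $A_2$, depending only on $(M,h)$ and $\Lambda$, such that $J_k\le A_2$ whenever $[\nabla g^k]_{r^2}\le1$. In particular $J_1\le A_2$. If $r^2\le t_k$, then $[\nabla g^{k+1}]_{r^2}\le1$ by \eqref{tk} and \eqref{s2}, so that $J_{k+1}\le A_2$. If $r^2>t_k$, then \eqref{s3} and \eqref{s4} give $J_{k+1}\le J_k+(1+A_1/c_1)\varepsilon_k$. Hence $J_k\le A_2+1+A_1/c_1$ for all $k$, and Fatou's lemma bounds $[\nabla g]_T$.

\medskip\noindent\emph{Proof of iii).} By \eqref{between}, $g^l(0)\ge g_0$ for all $l$. So \eqref{tk} and \eqref{final} yield
\begin{equation}\label{above}
g(t)\ge\A_tg_0-o(1)\,h\quad\text{as }t\to0 .
\end{equation}
Let $u$ be a competitor in \eqref{dist}. Then $|\A_tu-u|\le C\sqrt t$. Since $\sum_id\zeta_i=0$, we also have $|d(\A_tu)-\A_t(du)|\le C\sqrt t$. By Jensen's inequality,
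\[
\A_t(du)\otimes\A_t(du)\le\A_t(du\otimes du)\le\A_tg_0 .
\]
In view of \eqref{above}, $\A_tu$ is $(1+o(1))$-Lipschitz for $g(t)$. It follows that $\liminf_{t\to0}d_{g(t)}(x,y)\ge d_{g_0}(x,y)$.

Conversely, the functions $u_t=d_{g(t)}(\cdot,y)$ are uniformly Lipschitz and satisfy $du_t\otimes du_t\le g(t)$ almost everywhere. Let $u$ be their uniform limit along a sequence $t\to0$. Then $du_t\rightharpoonup du$ weakly in $L^2$. For every smooth vector field $Y$ and every continuous $\psi\ge0$, ii) gives
\[
\int\psi\,(du(Y))^2\le\liminf\int\psi\,g(t)(Y,Y)=\int\psi\,g_0(Y,Y).
\]
So $u$ is a competitor in \eqref{dist}, and $\limsup_{t\to0}d_{g(t)}(x,y)\le d_{g_0}(x,y)$. The convergence is uniform by equicontinuity. This completes the proof of Theorem \ref{main}. \qed

\medskip
The solution is within $\varepsilon$ of $g^1$ for $t\ge\varepsilon$. Since $s\in[s_0,s_0+1]$ is arbitrary and $\varepsilon$ is as small as we wish, we obtain infinitely many solutions with the same datum, as stated in Subsection \ref{open}.

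\subsection{Proof of Theorem \ref{ricci}}

Let $g$ be given by Theorem \ref{main}, and let $\Phi_t$, $0<t\le T$, be the flow of $-X$ with $\Phi_T={\rm id}$. Then $\hat g(t)=\Phi_t^*g(t)$ is a smooth Ricci flow, and $(M,\hat g(t))$ is isometric to $(M,g(t))$. The curvature bound is iv). By iii), $\Phi_t$ is a bijection from $(M,d_{\hat g(t)})$ to $(M,d_{g_0})$ which distorts distances by $o(1)$. It carries ${\rm vol}_{\hat g(t)}$ to ${\rm vol}_{g(t)}$, which converges to ${\rm vol}_{g_0}$ in total variation by ii). \qed

\begin{thebibliography}{99}

\bibitem{CDP} A. Cheskidov, M. Dai and S. Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations}, arXiv:2511.09556.

\bibitem{CH} A. Cheskidov and H. Hou, \emph{Global existence of smooth solutions to the Navier--Stokes equations for initial data with infinite energy}, arXiv:2610.18797.

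\bibitem{CL} J. Chu and M.-C. Lee, \emph{Ricci--DeTurck flow from rough metrics and applications}, arXiv:2204.05843.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{CR} R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem{DSS} A. Deruelle, F. Schulze and M. Simon, \emph{On the regularity of Ricci flows coming out of metric spaces}, arXiv:1904.11870.

\bibitem{DeT} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. 18 (1983), 157--162.

\bibitem{GJ} J. Garnett and P. Jones, \emph{The distance in BMO to $L^\infty$}, Ann. of Math. 108 (1978), 373--393.

\bibitem{GS} P. Gianniotis and F. Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. 22 (2018), 3925--3977.

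\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012), 209--235.

\bibitem{KL2} H. Koch and T. Lamm, \emph{Parabolic equations with rough data}, arXiv:1310.3658.

\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LaS} T. Lamm and M. Simon, \emph{Ricci flow of $W^{2,2}$-metrics in four dimensions}, arXiv:2109.08541.

\bibitem{LL} M.-C. Lee and S. S. Y. Liu, \emph{Ricci--DeTurck flow from initial metric with Morrey-type integrability condition}, arXiv:2407.06575.

\bibitem{LiS} F. Litzinger and M. Simon, \emph{Ricci--DeTurck flow of almost continuous $L^2$-metrics, and metrics with distributional scalar curvature bounded from below}, arXiv:2511.23234.

\bibitem{Mo} J. Moser, \emph{On a pointwise estimate for parabolic differential equations}, Comm. Pure Appl. Math. 24 (1971), 727--740.

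\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{No} J. Norris, \emph{Heat kernel asymptotics and the distance function in Lipschitz Riemannian manifolds}, Acta Math. 179 (1997), 79--103.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.

\bibitem{Si} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002), 1033--1074.

\bibitem{ST} M. Simon and P. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021), 913--948.

\bibitem{Wo} T. Wolff, \emph{Two algebras of bounded functions}, Duke Math. J. 49 (1982), 321--328.

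\end{thebibliography}
\end{document}
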